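\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\E{\mathbb E}
\def\Ac{\mathcal A}\def\Gc{\mathcal G}\def\Lc{\mathcal L}\def\Nc{\mathcal N}
\def\Qc{\mathcal Q}\def\Xc{\mathcal X}\def\hf{\mathfrak h}
\def\half{\tfrac12}\def\Rm{\check R}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[The scaling limit of the Heisenberg chain]{Quantum $SL_2$, curvature and the scaling limit of the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
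Chapon and Chhaibi showed that the random walk on the quantum group with parameter $e^{-r\hbar}$ becomes, as $\hbar\to0$, a Brownian motion on a space of curvature parameter $r$. This walk carries a natural time evolution: the quantum Heisenberg chain with anisotropy $\cosh(r\hbar)$, at infinite temperature.

We prove that the evolution has a semi-classical limit as well. When magnetization, space and time are measured in the units $\hbar^{-1}$, $\hbar^{-2}$ and $\hbar^{-3}$, the height operators converge at a polynomial rate to a commutative random field $X^r$. The same field is the scaling limit of a classical lattice of dressing orbits. For $r=0$, the transferred magnetization has variance asymptotic to $c\,t^{2/3}$ with $c>0$, and its counting statistics converge. For $r>0$, we obtain the limit of the spin correlations and of the counting statistics throughout the easy-axis crossover window.

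The proof uses the fusion of representations to trade a long evolution of spins $\frac12$ for a short evolution of very large spins, to which the orbit method applies.
\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}
The normalized trace of a matrix is $\tr$. Tracial states are written $\tau$, and $\|X\|_2^2=\tau(X^\dagger X)$. The symbol $f\ll g$ means $f=O(g)$, and $\log x$ stands for $\log(2+x)$ in estimates. The letters $c,C$ denote positive constants, and $c_0$ is a sufficiently small absolute constant.

For $\eta\ge0$ we put $[x]=\sinh(\eta x)/\sinh\eta$, which is $x$ if $\eta=0$. Finite dimensional estimates are proved for $\eta>0$, with constants independent of $\eta$. They extend to $\eta=0$ by continuity.

\section{Statement of the problem}

We first describe two lines of work, one from quantum probability and one from the theory of transport. The question that joins them closes the section.

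\subsection{Quantum walks and curvature}
Attach a copy of $\C^2$ to each $x\in\Z$, with Pauli matrices $\sigma^1_x,\sigma^2_x,\sigma^3_x$, and let $\tau$ be the product of the normalized traces. The partial sums of these matrices form Biane's quantum random walk \cite{B91}. After $\hbar^{-2}$ steps and multiplication by $\hbar$, commutators disappear and a Brownian motion in $\R^3$ remains.

Chapon and Chhaibi \cite{CC} add the steps with the coproduct
\begin{equation}\label{eq:coproduct}
\Delta E=E\otimes e^{\eta S}+e^{-\eta S}\otimes E,\qquad \Delta S=S\otimes1+1\otimes S,\qquad \eta=r\hbar ,
\end{equation}
of the quantum group. Their limit is the process of Bougerol and Jeulin \cite{BJ02} on a hyperbolic space. Its radial part interpolates between the Euclidean norm at $r=0$ and Pitman's transform at $r=\infty$. We keep two of their ideas. The deformation parameter is the product of a Planck constant and a curvature. And large representations behave like dressing orbits, as Kirillov's orbit method predicts.

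\subsection{A time evolution for the walk}
From now on the index $x$ of the walk is a position. The Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_x h_{x,x+1},\qquad
h_{x,x+1}=\frac{\eta}{2\sinh\eta}\left(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}+\cosh\eta\ \sigma^3_x\sigma^3_{x+1}\right)
\end{equation}
commutes with the iterated coproduct, up to boundary terms \cite{PS90}. This is the XXZ chain, and $\eta=0$ is Heisenberg's isotropic chain. The state $\tau$ is its equilibrium at infinite temperature. Write $O(t)=e^{itH}Oe^{-itH}$ for the infinite volume dynamics and $S_x=\half\sigma^3_x$. The \emph{height operators} are defined by
\begin{equation}\label{eq:height}
B(0,t)=\int_0^t i[h_{0,1},S_0](s)\,ds,\qquad B(x,t)-B(x-1,t)=S_x(t).
\end{equation}
Thus $B(\cdot,0)$ is the diagonal coordinate of the walk, and $B(0,t)$ is the magnetization gained by the left half-line up to time $t$. Heights at different times do not commute.

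\subsection{Superdiffusion}
Simulations at $\eta=0$ show that $B(0,t)$ has variance of order $t^{2/3}$, and that spin correlations are close to the stationary Kardar--Parisi--Zhang (KPZ) function \cite{Z11,LZP19}. A kinetic explanation of the exponent was given in \cite{GV19}; see \cite{BGI21} for a review. The same behavior is seen in the classical lattice of Krajnik and Prosen \cite{KP20}. The universality class is nevertheless a puzzle. Several two-point quantities agree with KPZ \cite{T24}, while the law of the transferred magnetization does not, either numerically \cite{KSIP} or in experiment \cite{R24}. A recent hydrodynamic account is \cite{KUD26}.

On the mathematical side, conserved charges give lower bounds on transport \cite{MKP17,D22}. The closest work to ours is the recent preprint \cite{XXZ26}. It obtains the dynamical exponent $3/2$ and the crossover time $\eta^{-3}$ to leading power, and it reports independent work of Cao, Yu and Li on the exponents. It leaves open the scaling function, as well as the behavior of correlations when $t\eta^3$ is of order one. That window is exactly the regime $\eta=r\hbar$, $t\asymp\hbar^{-3}$.

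\begin{question}\label{question}
Does the semi-classical limit of the quantum walk extend to its time evolution? In other words, do the height operators have a scaling limit at and near the isotropic point? Is that limit commutative, and is it shared by quantum and classical chains?
\end{question}

\section{Statement of the main result}

\subsection{Definitions}\label{sec:def}
On the quantum side, fix $r\ge0$, take $\eta=r\hbar$ in \eqref{eq:H}, and set
$$X^{r,\hbar}(x,t)=2\hbar\,B\big(\lfloor x/\hbar^2\rfloor,\,t/\hbar^3\big).$$

On the classical side, let $0\le\kappa\le1$ and $\{x\}=\sinh(\kappa x)/\kappa$. To a point $p=(p^1,p^2,s)$ of the unit sphere we attach the matrix
$$\mathsf L_p(u)=\begin{pmatrix}\{iu+s\}&\bar e\\ e&\{iu-s\}\end{pmatrix},\qquad
e=(p^1+ip^2)\sqrt{\frac{\{1-s\}\{1+s\}}{1-s^2}} .$$
The pairs $(s,e)$ fill the surface $|e|^2+\{s\}^2=\{1\}^2$, which is a dressing orbit of \cite{CC}. The equation
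\begin{equation}\label{eq:refactor}
\mathsf L_{p_1}(1-w)\,\mathsf L_{p_2}(-1-w)=\mathsf L_{p_1'}(-1-w)\,\mathsf L_{p_2'}(1-w)\qquad(w\in\C)
\end{equation}
defines a bijection $\mathsf Y:(p_1,p_2)\mapsto(p_1',p_2')$. It preserves $s_1+s_2$ and the uniform measure (Lemma \ref{lem:crossing}).

Put a point of the sphere on each edge of $\Z^2$, so that in every square $\mathsf Y$ maps (bottom, right) to (left, top). There is a unique law under which the points along every up-right path are independent and uniform. Let $\hf^\kappa:\Z^2\to\R$ vanish at the origin and increase by $s$ along each edge. This is the lattice Landau--Lifshitz model of \cite{KP20,KIPP21}. We rescale it as
$$\Xc^{r,\varepsilon}(x,t)=2\varepsilon\,\hf^{r\varepsilon}\Big(\big\lfloor\tfrac38(x\varepsilon^{-2}+t\varepsilon^{-3})\big\rfloor,\ \big\lfloor\tfrac38(x\varepsilon^{-2}-t\varepsilon^{-3})\big\rfloor\Big).$$

\subsection{Main result}

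\begin{thm}[Main Theorem]\label{thm:main}
For each $r\ge0$ there is a real, square integrable random field $X^r$ on $\R^2$ with the following properties. Here $\delta_0=10^{-3}$, and the error terms are uniform when $r$, the points $P_j\in\R^2$ and the numbers $\xi_j\in\R$ stay bounded.
\begin{enumerate}
\item \emph{(Quantum chain.)} As $\hbar\to0$,
\begin{align*}
\tau\big(e^{i\xi_1X^{r,\hbar}(P_1)}\cdots e^{i\xi_lX^{r,\hbar}(P_l)}\big)&=\E\, e^{i\sum_j\xi_jX^r(P_j)}+O(\hbar^{\delta_0}),\\
\tau\big(X^{r,\hbar}(P_1)X^{r,\hbar}(P_2)\big)&=\E\, X^r(P_1)X^r(P_2)+O(\hbar^{\delta_0}).
\end{align*}
\item \emph{(Classical lattice.)} As $\varepsilon\to0$, the finite dimensional laws of $\Xc^{r,\varepsilon}$ converge to those of $X^r$, together with their second moments.
\item \emph{(Counting statistics.)} Measure $\sum_{x\le0}\sigma_x^3$ at times $0$ and $t/\hbar^3$ in a finite chain, and let the volume go to infinity. Then $\hbar$ times the difference of the two outcomes converges in law to $X^r(0,t)$.
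\item \emph{(The limit.)} The field $X^r$ has stationary increments, has the same law as $-X^r$, and $X^r(\cdot,0)$ is a two-sided standard Brownian motion. Its finite dimensional laws and second moments are continuous in $r$. For $\lambda>0$, the field $\lambda X^{r}(x/\lambda^2,t/\lambda^3)$ has the law of $X^{r/\lambda}$. Finally,
$$\E X^0(0,t)^2=c_\star|t|^{2/3}\qquad\text{with }0<c_\star<\infty .$$
\end{enumerate}
\end{thm}

This answers Question \ref{question} for $r\geq0$. In the usual terms of transport it reads as follows.

\begin{corollary}\label{cor:transport}
Let $\Psi(r)=\E X^r(0,1)^2$, a continuous function with $\Psi(0)>0$. As $t\to\infty$ with $r=\eta t^{1/3}$ bounded, and for every $\phi\in C_c^2(\R)$,
\begin{align*}
4\,\tau\big(B(0,t)^2\big)&=t^{2/3}\big(\Psi(r)+O(t^{-\delta_0/3})\big),\\
\sum_x\phi(xt^{-2/3})\,\tau\big(\sigma_x^3(t)\sigma_0^3\big)&=\frac12\int\phi''(x)\,\E X^r(x,1)^2\,dx+o(1).
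\end{align*}
\end{corollary}
\begin{proof}
Take $\hbar=t^{-1/3}$. The correlation $\tau(\sigma_x^3(t)\sigma_0^3)$ is half the second difference in $x$ of $4\tau(B(x,t)^2)$, and we sum by parts.
\end{proof}

The same limit holds for integrable quantum circuits with arbitrary fixed spins (Remark \ref{rmk:circuits}). Being symmetric, $X^0(0,1)$ does not have the skewed law of the stationary KPZ height. We do not decide whether the two-point function of $X^0$ is the KPZ one. Nor do we treat $r\to\infty$, the easy-plane side, or finite temperature.

\subsection{Structure of the paper}
Section \ref{sec:flows} embeds the chain in a lattice with one direction for each representation and each spectral parameter. Its translations commute, so heights become scalar functions on a measure space. Section \ref{sec:memory} proves that a representation forgets its magnetization at a definite rate. Section \ref{sec:fusion} is the heart of the paper. There the fusion rule becomes a linear elliptic equation with a small source, and we deduce that every direction is close to a combination of space and time. In Section \ref{sec:classical} we choose two directions of very large spin and pass to dressing orbits. No earlier bound on transport is used.

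\section{Commuting flows}\label{sec:flows}

\subsection{\texorpdfstring{$R$}{R}-matrices}
Let $V_n$ be the unitary representation of dimension $n+1$ of the relations $SE-ES=E$, $EF-FE=[2S]$, $F=E^\dagger$. The operator
$$L_n(u)=\begin{pmatrix}[iu+\half+S]&F\\E&[iu+\half-S]\end{pmatrix}$$
satisfies $L_n(u)^\dagger=L_n(-\bar u)$ and $L_n(u)L_n(-u)=[\frac{n+1}2]^2-[iu]^2$. A \emph{type} is a pair $z=(n,u)$ with $n\ge1$ and $u\in\R$, and we write $|z|=n+|u|$. A word of types has the monodromy $T(w)=L_{n_1}(u_1-w)L_{n_2}(u_2-w)\cdots$, a $2\times2$ matrix of operators on $V_{n_1}\otimes V_{n_2}\otimes\cdots$. Its extreme coefficients in $e^{i\eta w}$ give back the coproduct \eqref{eq:coproduct} and its opposite.

We use three classical facts. On $V_n\otimes V_m$, put $j_1=n/2$, $j_2=m/2$, $S=S_1+S_2$ and $K=e^{\eta(S_1-S_2)}$.

\smallskip\noindent
{\bf (F1) Clebsch--Gordan coefficients} \cite{KK89,KLS}. There is a real orthonormal basis $|J,M\rangle$, adapted to the decomposition under $\Delta$, in which $K$ preserves $M$ and is tridiagonal in $J$. This is the recurrence of the $q$-Hahn polynomials. The entry between $J$ and $J-1$ is
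$$K_J=\frac{2\sinh\eta}{[2J]}\sqrt{\frac{\prod_\pm[J\pm M]\,[J\pm(j_1-j_2)]\,[j_1+j_2+1\pm J]}{[2J-1][2J+1]}} .$$
Exchanging $n$ and $m$ changes the diagonal entry by $\pm2\sinh(\eta M)\frac{[j_1-j_2][j_1+j_2+1]}{[J][J+1]}$.

\smallskip\noindent
{\bf (F2) Intertwiners} \cite{J85,KR87}. The monodromies of $(n,u)(m,v)$ and $(m,v)(n,u)$ are intertwined by the map $V_n\otimes V_m\to V_m\otimes V_n$ given by
\begin{equation}\label{eq:R}
\Rm(\delta)=\Gc_{v,u}\,\mu\,\Gc_{u,v}^{-1},\qquad \Gc_{u,v}=e^{-i\eta(uS_1+vS_2)},\qquad \frac{\mu_J}{\mu_{J-1}}=\frac{[J+i\delta]}{[J-i\delta]} .
\end{equation}
Here $\delta=u-v$, $\mu|J,M\rangle=\mu_J|J,M\rangle$ and $\mu_{j_1+j_2}=1$. These maps satisfy the braid relation, and exchanging two types twice gives the identity. They are unitary for real $\delta$, and trivial for equal types. For $m=1$, $\Rm(\delta)$ is a multiple of $L_n(\delta)$ followed by the exchange of factors.

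\smallskip\noindent
{\bf (F3) Fusion} \cite{KR87,CP91}. The module $(n,u+\frac i2)(n,u-\frac i2)$ has two composition factors: $(n+1,u)(n-1,u)$, and a line on which $S=0$. Its $R$-matrices with other modules preserve the filtration and induce those of the two factors, up to scalars.

\smallskip
One consequence of \eqref{eq:R} will serve for crude bounds. If $\eta(n+m)\le1$, $|\delta|\le4$, and $\delta$ is at distance at least $d\in(0,1]$ from the zeros and poles of the ratios $\mu_J/\mu_{J-1}$, then
\begin{equation}\label{eq:crude}
\|\Rm(\delta)\|\,\|\Rm(\delta)^{-1}\|\ll((n+m)/d)^C .
\end{equation}

\subsection{The lattice of all types}
The construction below is Baxter's $Z$-invariance \cite{Ba78} in operator form. Let $\Gamma$ be the free Abelian group on the set of types, ordered coordinatewise. To a box $[f,f']$ attach the matrix algebra of the tensor product read along any increasing path from $f$ to $f'$. By (F2), conjugation by $R$-matrices identifies the different paths consistently. A path in a box extends to a path in any larger box. This gives an inductive limit $\Ac$ with a trace $\tau$, and $\Gamma$ acts on it by trace preserving automorphisms $U_f$.

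The edges of an increasing path carry independent tensor factors. In particular $\Ac=\Ac_-\otimes\Ac_+$, where the \emph{past} $\Ac_-$ is generated by the boxes $[f,0]$ and the \emph{future} $\Ac_+$ by the boxes $[0,f]$. The spin chain is the line spanned by $\mathbf e=(1,0)$. Site $x$ is the edge from $(x-1)\mathbf e$ to $x\mathbf e$.

Since $R$-matrices conserve $S$, the signed sum $B_f$ of the operators $S$ along a path from $0$ to $f$ depends only on $f$. We have
\begin{equation}\label{eq:cocycle}
B_{f+f'}=B_f+U_fB_{f'},\qquad \|B_f\|_2^2=\sum_{z=(n,u)} f_z\,\frac{n(n+2)}{12}\quad\text{if }f\ge0 .
\end{equation}
For two words $A,A'$, with $\Rm$ the intertwiner from $AA'$ to $A'A$,
\begin{equation}\label{eq:gram}
\tau(B_AB_{A'})=\tr\big(\Rm\,(S\otimes1)\,\Rm^{-1}(S\otimes 1)\big).
\end{equation}

\subsection{Spectral representation}

\begin{lemma}\label{lem:spectral}
There are a $\sigma$-finite measure $\nu$ and functions $y_f$ of modulus one, with $y_{f+f'}=y_fy_{f'}$, such that $B_f\mapsto y_f-1$ extends to an isometry into $L^2(\nu)$. Almost everywhere, $y_n(u):=y_{(n,u)}$ extends to $|\Im u|<\half$ as $e^{i\varphi_n(u)}$, where $\varphi_n$ is holomorphic, real on $\R$, and of polynomial growth in closed substrips. The map $(u_1,u_2)\mapsto y_n(u_1)y_n(u_2)-1$ is holomorphic with values in $L^2(\nu)$.
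\end{lemma}
\begin{proof}
Restrict first to rational spectral parameters. The function $\psi(f)=\|B_f\|_2^2$ is real and negative definite. By the L\'evy--Khintchine formula \cite[\S18]{BF75}, it is the sum of a quadratic form and of $\int|y_f-1|^2d\nu$, with $\nu$ a symmetric measure on the characters. The quadratic form vanishes, because $\psi(Nf)=O(N)$ by \eqref{eq:cocycle}. Polarization gives the isometry. It extends to real parameters since \eqref{eq:gram} is continuous.

The kernel \eqref{eq:gram} is holomorphic as long as all spectral parameters satisfy $|\Im u|<\half$. Hence the vector valued Taylor series of $B_A$ at real points converge in polydiscs of radius $\half$. Such functions have versions that are holomorphic almost everywhere, and the product formula extends by analyticity. So does the identity $y_n(u)\overline{y_n(\bar u)}=1$. The norm of $y_n(u)-1$ depends only on $\Im u$, so $y_n^{\pm1}$ grow at most polynomially in substrips, almost everywhere. This bounds $\Im\varphi_n$, and then $\varphi_n'$.
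\end{proof}

We identify vectors with their images in $L^2(\nu)$, where $U_f$ is multiplication by $y_f$. For $0\le\theta<\half$ put
$$y_{n,\theta}(u)=y_n(u+i\theta)\,y_n(u-i\theta),\qquad B_{n,\theta}(u)=y_{n,\theta}(u)-1 .$$
The function $y_{n,\theta}(u)$ has modulus one, and $B_{n,\theta}(u)$ is a self-adjoint element of $L^2(\Ac_+)$. We also set
$$v_n=1-y_n,\quad v_0=0,\quad \alpha_z=\arg y_z\in(-\pi,\pi],\quad k=\alpha_{\mathbf e},\quad\omega=\varphi_1'(0).$$

\begin{lemma}\label{lem:trotter}
The height operators \eqref{eq:height} are $B(x,t)=e^{i(kx+\omega t)}-1$.
\end{lemma}
\begin{proof}
For spins $\half$, $\Rm(u)=1+iu(h+\mathrm{const})+O(u^2)$. Let $f=(1,u)-\mathbf e$, and let $O$ act on $\ell$ consecutive sites. Move an edge of type $(1,u)$ from the left of these sites to two sites beyond their right end. This gives
$$U_fO=O+iu[H,O]+O(\ell^2u^2\|O\|),\qquad B_f=iu[h_{0,1},S_0]+O(u^2).$$
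By the Lieb--Robinson bound \cite{LR72}, $O(s)$ is a sum of operators $O_\ell$ on $\ell$ sites, with $\sum\ell^2\|O_\ell\|$ bounded for $|s|\le|t|$. Take $u=t/N$. A telescoping sum gives $U_f^jO=O(ju)+O(1/N)$ for $j\le N$. Therefore $B_{Nf}=\sum_{j<N}U_f^jB_f$ tends to $B(0,t)$, while $y_{Nf}\to e^{i\omega t}$ almost everywhere. Finally $B(x,t)=B_{x\mathbf e}+U_{x\mathbf e}B(0,t)$.
\end{proof}

\subsection{Neighboring types}
The norm of $v_n$ is of order $n$. Its increments are much smaller.

\begin{lemma}\label{lem:local}
If $\eta n\le 10c_0$, $u\in\R$ and $0\le\theta,\theta'<\half$, then
$$\|y_{n+1}(u)-y_n(u)\|_2^2+\|y_n'(u)\|_2^2\ll\log n,\qquad
\|y_{n,\theta}(u)-y_{n,\theta'}(u)\|_2^2\ll\frac{(\theta-\theta')^2\log^3n}{(1-\theta-\theta')^2}.$$
\end{lemma}
\begin{proof}
Let $Z(\delta)=\Rm(\delta)S_1\Rm(\delta)^{-1}-S_1$. For two types $a,b$, the operator $B_{a-b}$ is $Z$ placed on the path $-b\to0\to a$. Note that $2S_1=S+\eta^{-1}\ln K$, and that the spin $J$ component has trace $O((J+1)/n^2)$.

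For the types $(n+1,u),(n,u)$, facts (F1) and (F2) show that $\Rm K\Rm^{-1}-K$ is diagonal with entries $O(\eta n/J)$. For $(n,u),(n,v)$ and complex $|\delta|\le\half$, conjugation by $\mu$ multiplies the off-diagonal entries of $K$ by $1+O(|\delta|/J)$, and these entries are $O(\eta n)$. In both cases $K$ and its conjugate are within $O(\eta n)$ of the identity, and the factors $\Gc$ have bounded condition number. The power series of the logarithm gives $\|Z\|_2^2\ll\log n$ in the first case, and
\begin{equation}\label{eq:Z}
\|Z(\delta)\|_2^2\ll|\delta|^2\log n
\end{equation}
in the second. This proves the first estimate.

For four types $a_1,a_2,b_1,b_2$ of the same spin, a translation gives
$$\tau\big((B_{a_1+a_2}-B_{b_1+b_2})^2\big)=\tau\big((B_{a_2-b_2}-B_{b_1-a_1})^2\big).$$
On the right, each of the two terms is an operator $Z$ on one past edge and one future edge. Past and future are independent. So the cross term pairs the two operators $Z$ through the tensor product of two bilinear forms
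$$(P,Q)\mapsto\tr\big(\Rm(\delta)\,P\,\Rm(\delta)^{-1}Q\big),$$
where $P$ and $Q$ act on the same tensor factor. The value of $\pm\delta$ is the difference of the spectral parameters of $a_2,b_1$, or of $a_1,b_2$. Continue analytically to the parameters $u\pm i\theta$ for $a_1,a_2$ and $u\pm i\theta'$ for $b_1,b_2$. The left side becomes the squared norm that we want. The operators $Z$ obey \eqref{eq:Z} with $|\delta|=|\theta-\theta'|$, and the forms are taken at $\delta=\pm i\sigma$, with $\sigma=\theta+\theta'<1$.

Exchanging $P$ and $Q$ changes the sign of $\delta$, so take $\delta=i\sigma$. Then $\Rm$ is positive by \eqref{eq:R}, and the form is at most $\|\Rm^{-1}\|\,\|\Rm^{1/2}P\|_2\|Q\Rm^{1/2}\|_2$. The partial quantum traces of $\mu$ are scalars, and their weights $e^{\pm2\eta S}$ are bounded above and below. Hence the partial traces of $\Rm$ are $O(\tr\mu)$. The sequence $\mu_J$ decreases to $\mu_n=1$, with $\mu_J\ll(n/J)^2$ for $J\geq1$ and $\mu_0\ll n^2/(1-\sigma)$. So each form has norm $O(\log n/(1-\sigma))$.
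\end{proof}

\section{Loss of memory}\label{sec:memory}

Fix a large number $\Lambda$ with $\eta\Lambda\le c_0$. We write $f\prec f'$ if $f\ll f'\log^C\Lambda$, and we put
$$g=\sum_{1\le2^j\le2^{10}\Lambda}(1,2^j)\in\Gamma,\qquad \Theta(z)=\frac{|z|^4}{n^2}\quad\text{for }z=(n,u).$$
The spins $\half$ in $g$ act as probes, and $\Theta(z)$ is the number of steps of $U_g$ after which the type $z$ is forgotten. It is essential that the next bound be uniform as $\theta\to\half$.

\subsection{A spectral gap}

\begin{proposition}\label{prop:gap}
Let $z=(n,u)$ with $|z|\le8\Lambda$. Let $B$ be $B_z$ or $B_{n,\theta}(u)$, with $0\le\theta<\half$. For every integer $x\ge0$, the projection of $B$ on $L^2(U_g^x\Ac_+)$ has norm
$$\ll n\exp\left(-\frac{c\,x}{\Theta(z)\log^2n}\right).$$
\end{proposition}
\begin{proof}
{\bf Step 1: Reduction to a channel.} Consider the word $(n,u+i\theta)(m,u-i\theta)$, where either $m=n$, or $m=0$ and $\theta=0$. Let $T(w)$ be its monodromy. Let $T^\sharp(w)$ be the product in reverse order with the arguments negated, so that $TT^\sharp$ is a scalar.

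If $m=n$, we use the positive operator $\Rm(2i\theta)$ as a new inner product on $V_n\otimes V_n$. By (F2), the adjoint of $T(w)$ is then $T^\sharp(w)$ for real $w$. Adjoints and norms in this proof refer to that inner product. Define
$$\Phi_w(X)=\tr_{\C^2}\big(T(w)XT(w)^{-1}\big).$$
These maps are contractions for $\|\cdot\|_2$, and they commute by the braid relation. Let $\Phi$ be their product over the probes of $g$. For a word with real parameters, the projection in the statement is $\Phi^x(S)$, placed on the same word started at $xg$. The trace of its square is $\tr(\Phi^x(S)^2)$, and this identity extends analytically to our word.

Let $\mathsf F$ reverse the weight basis in each factor. It is unitary and its conjugation action commutes with $\Phi_w$. So the operators $X=\Phi^x(S)$ are self-adjoint, commute with $S$, and satisfy $\mathsf FX\mathsf F=-X$. Take any such $X$ with $\|X\|_2=1$. Put $R=|z|$ and use the first four probes $w=2^j\ge4R$. It suffices to prove that
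\begin{equation}\label{eq:goal}
\|\Phi_wX\|_2^2\ge1-\gamma\ \text{ for these four probes}\quad\Longrightarrow\quad \beta:=\frac{R^2\sqrt\gamma}{n}\gg\frac1{\log n}.
\end{equation}

{\bf Step 2: Small commutators.} By Pythagoras, the part of $TXT^{-1}$ that is traceless on $\C^2$ has norm at most $\sqrt\gamma$. So the traceless part of $D(w)=[T,X]T^\sharp$ is $O(R^4\sqrt\gamma)$ at the four probes. With $\zeta=i(u-w)+\half$ we have
\begin{align*}
T_{11}&=[\zeta+\tfrac S2]^2+A,& T^\sharp_{11}&=[1-\zeta+\tfrac S2]^2+A',& A&=F_1E_2-[\tfrac{S_1-S_2}2-\theta]^2,\\
T_{22}&=[\zeta-\tfrac S2]^2+A',& T^\sharp_{22}&=[1-\zeta-\tfrac S2]^2+A,& A'&=E_1F_2-[\tfrac{S_1-S_2}2+\theta]^2 .
\end{align*}
In particular $A'=A^\dagger$. Also $2\sinh\eta\ T_{21}=e^{\eta\zeta}E^+-e^{-\eta\zeta}E^-$. Here $E^+=\Gc\,\Delta E\,\Gc^{-1}$ with $\Gc=\Gc_{i\theta,-i\theta}$, and $E^-$ is the same with $-\eta$ in place of $\eta$. The other off-diagonal entries have the same form in $E^\pm$ or in $F^\pm=(E^\pm)^\dagger$. These four operators have norm $O(n)$.

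The entry $D_{21}$ is a combination of $e^{\pm\eta\zeta}$ and $e^{\pm3\eta\zeta}$. By Lagrange interpolation at the four probes, its extreme coefficients are $O(R^4\sqrt\gamma/(\eta R)^3)$. Up to bounded invertible factors, they are $\eta^{-3}[E^\pm,X]$. Thus
\begin{equation}\label{eq:commE}
\|[E^\pm,X]\|_2=\|[F^\pm,X]\|_2\ll R\sqrt\gamma\le\beta .
\end{equation}
Likewise $D_{11}-D_{22}$ is a combination of $1$ and $e^{\pm2\eta\zeta}$. Its extreme coefficients and \eqref{eq:commE} give $\|[A,X]e^{\pm\eta S}-[A',X]e^{\mp\eta S}\|_2\ll R^2\sqrt\gamma$. Adding the two signs,
\begin{equation}\label{eq:commY}
\|[Y,X]\|_2\ll n\beta,\qquad Y=A-A^\dagger .
\end{equation}

{\bf Step 3: $X$ is nearly a function of $J$.} We work in the basis $\Gc|J,M\rangle$, normalized. Let $x(M)$ be the entry of $X$ between $(J,M)$ and $(J',M)$, and let $e_J(M)^2=[J-M][J+M+1]$. This block contributes to $\|[E^+,X]\|_2^2+\|[F^+,X]\|_2^2$ a multiple of
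$$\sum_M(e_J-e_{J'})^2\big(|x(M)|^2+|x(M+1)|^2\big)+2e_Je_{J'}|x(M+1)-x(M)|^2 .$$
Since $e_J^2-e_{J'}^2=[J-J'][J+J'+1]$, all coefficients are comparable to their values at $\eta=0$. At $\eta=0$ the form is a multiple of the Casimir form of the adjoint action of $SU_2$. That form has a uniform gap, and its kernel consists of the functions of $J$. Hence
$$X=f(J)+Z,\qquad\|Z\|_2\ll\beta ,$$
with $f$ real. If $m=0$ there is only one value of $J$, and $\tr X=0$ gives \eqref{eq:goal}. Assume from now on that $m=n$.

{\bf Step 4: $f$ is nearly constant on $J\ge1$.} We first compute $Y$. Put $P=4\sinh^2\eta\,F_1E_2-K^{-1}$, with transpose $P^t$. Then
$$4\sinh^2\eta\ \Gc^{-1}Y\Gc=e^{2\eta\theta}(P+K)-e^{-2\eta\theta}(P^t+K).$$
Expanding the Casimir operator $\Omega=2\cosh\eta(2J+1)$ with \eqref{eq:coproduct} gives $\Omega K=e^\eta P+e^{-\eta}P^t$ and $K\Omega=e^{-\eta}P+e^\eta P^t$, up to a function of $S$. So $P$ is tridiagonal, with $P_{J,J-1}=e^{2\eta J}K_J$ and $P_{J-1,J}=e^{-2\eta J}K_J$. In our orthonormal basis, $Y$ is therefore real, antisymmetric and tridiagonal, with
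$$a_J:=Y_{J,J-1}=\frac{\cosh(\eta J)}{\sinh\eta}\sqrt{[J+2\theta][J-2\theta]}\;K_J .$$
For $J\ge2$ and $|M|\le J/2$, fact (F1) gives
$$a_J\asymp J\sqrt{n(n+1-J)},\qquad \frac{a_{J+1}}{a_J}=1+O\Big(\frac1J+\frac1{n+1-J}\Big).$$
The upper bound on $a_J$ also holds for $J=1$. Fix $M$ and put $z_l=Z_{l+1,l-1}$. Then
$$[Y,X]_{l,l-1}=-a_l(X_{ll}-X_{l-1,l-1})-a_{l+1}z_l+a_{l-1}z_{l-1}.$$
Divide by $a_l$ and sum over $I<l\le J$, where $I\ge1$ and $|M|\le I/2$. The terms in $z$ nearly telescope:
$$|f(J)-f(I)|\ll\sum_{I<l\le J}\frac{|[Y,X]_{l,l-1}|}{a_l}+\sum_{I<l<J}\Big(\frac{|z_l|}l+\frac{|z_l|}{n+1-l}\Big)+\sum_{l\in\{I,J\}}(|z_l|+|Z_{ll}|).$$
Let $h=2^{-j}n$. Square this bound, apply the Cauchy--Schwarz inequality, and sum over $M$ and over $I<J$ in $(h/4,h]$. The squares of the entries of $Z$ sum to $O(n^2\beta^2)$, and those of $[Y,X]$ to $O(n^4\beta^2)$. The sum of the $a_l^{-2}$ involved is $O(\log n/(hn^2))$. Since there are $\asymp h$ values of $M$, we obtain
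$$\sum_{I,J\in(h/4,h]}|f(J)-f(I)|^2\ll n^2\beta^2\log n .$$
Thus the means of $f$ on consecutive dyadic blocks differ by $O(n\beta\sqrt{\log n}/h)$. Summing over the blocks, there is a constant $b$ with $\sum_{J\ge1}J\,|f(J)-b|^2\ll n^2\beta^2\log^2n$.

{\bf Step 5: Parity.} We have shown that $X=X_0+O(\beta\log n)$, where $X_0=b+b'\Pi$ and $\Pi$ is the projection on $J=0$. Since $\tr\Pi\le\frac14$ and $\tr(\Pi\,\mathsf F\Pi\mathsf F)\ge0$, we have $\tr(X_0\mathsf FX_0\mathsf F)\ge-\frac13\|X_0\|_2^2$. But $\tr(X\mathsf FX\mathsf F)=-1$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Weighted estimates}
Put $\lambda=1-\Lambda^{-2}$, $\mathsf m=(1-\lambda)/(1-\lambda y_g)$ and $\rho=|\mathsf m|^2\le1$. The weight $\rho$ selects wavelengths larger than $\Lambda^2$. The vectors $U_g^xB_g$ are orthogonal, so $y_g$ is uniformly distributed on the circle under $|1-y_g|^2\nu$, a measure of mass $O(\log\Lambda)$. Hence
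\begin{equation}\label{eq:bad}
\int(1-\rho)\,d\nu=\int\frac{\lambda|1-y_g|^2}{|1-\lambda y_g|^2}\,d\nu\prec\Lambda^2 .
\end{equation}
Let $\theta_*=\half-\Lambda^{-C_1}$, where the constant $C_1$ is fixed in Section \ref{sec:fusion}. The quadratic errors met there are controlled by
$$Q_n(u)=\sum_\pm|y_{n\pm1}-y_n|^2+|y_n'|^2+\frac{|v_n|^2}{n^2}+\int_0^{\theta_*}|y_{n,\theta}-y_n^2|\,|\partial_\theta y_{n,\theta}|\,d\theta ,$$
where all functions are evaluated at $u$.

\begin{corollary}\label{cor:Q}
For $n\le4\Lambda$ and $u\in\R$, we have $\int Q_n(u)\,\rho\,d\nu\prec\Theta(n,u)/\Lambda^2$.
\end{corollary}
\begin{proof}
Lemma \ref{lem:local} gives $\int Q_n\,d\nu\prec1$, because $\int_0^{\theta_*}d\theta/(1-2\theta)\prec1$. This settles the case $|u|\ge\Lambda$, where $\Theta\ge\Lambda^2$.

Otherwise, let $Z=\sum b_iB_i$ be a combination of vectors as in Proposition \ref{prop:gap}, with types within distance one of $(n,u)$. Expanding $\rho$ in powers of $y_g$ gives
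$$\int|Z|^2\rho\,d\nu\le\Lambda^{-2}\sum_{x\in\Z}|\langle Z,U_g^xZ\rangle| .$$
Bound the terms with $|x|\le C\Theta\log^3\Lambda$ by $\|Z\|_2^2$. Bound the others by Proposition \ref{prop:gap}, using $B_i\in L^2(\Ac_+)$. For any fixed $C_2$ this yields
$$\int|Z|^2\rho\,d\nu\prec\Theta\Lambda^{-2}\|Z\|_2^2+\Lambda^{-C_2}\Big(\sum|b_i|\Big)^2 .$$
By \eqref{eq:crude} and Cauchy's formula, $y_n'$ and $\partial_\theta y_{n,\theta}$ agree, up to any power of $\Lambda^{-1}$, with difference quotients whose step is a fixed power of $\Lambda^{-1}$. So the gain $\Theta\Lambda^{-2}$ applies to the square of each factor in $Q_n$. The Cauchy--Schwarz inequality concludes.
\end{proof}

\section{Fusion and the comparison of flows}\label{sec:fusion}

Put $c_n=n(n+2)/3$. The next theorem says that one step in the direction $(n,u)$ amounts to a shift by $c_n$ sites and an evolution for the time $c_nu$.

\begin{thm}\label{thm:compare}
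Let $z=(n,u)$, $a\in\R$ and $\ell=|z|(1+|a|)^{1/4}$. If $\eta\ell$ is smaller than an absolute constant, then
$$\big\|e^{ia\alpha_z}-e^{iac_n(k+u\omega)}\big\|_2\ll\ell\,\log^C\ell .$$
\end{thm}

The exponent $\frac14$ is smaller than the exponent $\frac13$ of the heights, and this is the source of universality. We keep the notation of Section \ref{sec:memory}, and we measure errors with the norm
$$\Nc(f)=\inf_{f=f_1+f_2}\Big(\int|f_1|\,\rho\,d\nu+\Lambda\|f_2\|_2\Big).$$

\subsection{From fusion to a linear equation}
Let $p_n=1-(n+1)^{-2}$, the relative dimension of the large factor in (F3). Let $s(u)=1/(2\cosh\pi u)$ and
$$(\Lc v)_n=v_n-p_n\,s*(v_{n+1}+v_{n-1}),\qquad n\geq 1 .$$
This operator is familiar from the thermodynamic Bethe ansatz at infinite temperature \cite{Ta99}, as is the strip $|\Im u|<\half$ from quasilocal charges \cite{IMPZ}. Here it arises without any diagonalization of $H$.

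\begin{proposition}\label{prop:linear}
If $|(n,u)|\le2\Lambda$, then $\Nc\big((\Lc v)_n(u)\big)+\Nc\big((\Lc v)_n'(u)\big)\prec\Theta(n,u)/\Lambda^2$.
\end{proposition}
\begin{proof}
{\bf Step 1: The defect of fusion averages out.} Put
$$\xi(u')=y_{n,\theta_*}(u')-p_n\,y_{n+1}(u')y_{n-1}(u')-(1-p_n).$$
As a vector, $\xi(u')=B_{n,\theta_*}(u')-p_nB_{(n+1,u')+(n-1,u')}$. We have $|\xi|\le2$ and $\|\xi\|_2\ll\Lambda$.

Let $0<d\le|u'-u''|\le1$, and pair $\xi(u')$ with either term of $\xi(u'')$ by \eqref{eq:gram}. Since $u'\ne u''$, this finite dimensional trace stays regular when the first $\theta_*$ is moved to $\half$. There, by (F3), it splits over the two composition factors. The line contributes zero and the other factor has weight $p_n$. So the pairing vanishes at $\half$. By \eqref{eq:crude} and Cauchy's formula,
$$|\langle\xi(u'),\xi(u'')\rangle|\ll\Lambda^{-C_1}(\Lambda/d)^C .$$
Take $d=\Lambda^{-200}$ and then $C_1$ large. The mean of $\xi$ over any interval of length $\Lambda^{-100}$ now has norm $O(\Lambda^{-40})$.

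Let $\phi$ be a function with $|\phi(u')|+|\phi'(u')|\ll e^{-|u'-u|}$. Freeze $\phi\,y_n^{-2}$ on each such interval. The error is controlled by Lemma \ref{lem:local} and by the bounds on $\xi$. We get
\begin{equation}\label{eq:null}
\Big\|\int\phi(u')\,y_n(u')^{-2}\xi(u')\,du'\Big\|_2\ll\Lambda^{-40}.
\end{equation}

{\bf Step 2: Linearization.} Write $y,y_\pm$ for $y_n,y_{n\pm1}$ at $u'$, and $y^\circ=y_n(u)$. Let
$$h_\theta=\varphi_n(u'+i\theta)+\varphi_n(u'-i\theta)-2\varphi_n(u').$$
This is real, and $e^{ih_\theta}=y_{n,\theta}/y^2$. Therefore
$$\big|ih_{\theta_*}-(e^{ih_{\theta_*}}-1)\big|\le\int_0^{\theta_*}|1-e^{ih_\theta}|\,|\partial_\theta h_\theta|\,d\theta\le Q_n(u').$$
Insert the definition of $\xi$, and the identities
$$y_+y_--y^2=y(y_++y_--2y)+(y_+-y)(y_--y),\qquad y^{-1}-y=2(1-y)-|1-y|^2 .$$
This gives
$$ih_{\theta_*}=y^{-2}\xi+y^{-1}\big(p_n(y_++y_--2y)+2(1-p_n)(1-y)\big)+O(Q_n(u')).$$
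Also $i(\varphi_n(u')-\varphi_n(u))\,y^\circ=y-y^\circ+O(|\varphi_n(u')-\varphi_n(u)|^2)$. Both this error and $|y-y^\circ|^2$ are $O(|u'-u|\int_{[u,u']}Q_n)$. Multiply the last display by $y^\circ$, replace $y^\circ/y$ by $1$, and add. We find
\begin{multline}\label{eq:pointwise}
iy^\circ\big(\varphi_n(u'+i\theta_*)+\varphi_n(u'-i\theta_*)-2\varphi_n(u)\big)\\
=2v_n(u)-p_n(v_{n+1}+v_{n-1})(u')+y^\circ y^{-2}\xi+O\Big(Q_n(u')+|u'-u|\int_{[u,u']}Q_n\Big).
\end{multline}

{\bf Step 3: Return to the real line.} The Poisson formula for the strip reads
$$\varphi_n=s_**\big(\varphi_n(\cdot+i\theta_*)+\varphi_n(\cdot-i\theta_*)\big),\qquad s_*(u)=\frac1{4\theta_*\cosh(\pi u/2\theta_*)},\qquad\int s_*=\half .$$
Integrate \eqref{eq:pointwise} against $s_*(u-u')$ and against $s_*'(u-u')$. The left side gives $0$ and $-v_n'(u)$ respectively. On the right, the term in $\xi$ is handled by \eqref{eq:null}, and the remainder by Corollary \ref{cor:Q}. Replacing $s_*$ by $s$ costs $O(\Lambda^{1-C_1})$ in $L^2(\nu)$. What is left are the two claimed bounds.
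\end{proof}

\subsection{The Green function}
The Neumann series of $\Lc^{-1}$ defines positive measures $G_{nm}$ on $\R$, such that $f_n=\sum_mG_{nm}*(\Lc f)_m$ for smooth, compactly supported $f$. They are explicit. Let $2\varsigma$ be the modulus of the Fourier variable, so that $\hat s=1/(2\cosh\varsigma)$. With $N=n+1$, the homogeneous recurrence has the solutions
$$b_n=\sum_{j=1}^{n}\frac{2j(N-j)}Ne^{(N-2j)\varsigma},\qquad e_n=e^{-N\varsigma}\Big(\sinh\varsigma+\frac{\cosh\varsigma}N\Big),$$
with $b_0=0$ and $b_1=e_0=1$. Hence
$$\hat G_{nm}=2p_m^{-1}\cosh\varsigma\ b_{n\wedge m}\,e_{n\vee m}.$$
At $\varsigma=0$ we have $b_n=c_n$. So $G_{nm}$ has mass $O((n\wedge m)^2/(n\vee m))$.

Let $P_a(u)=a/(\pi(a^2+u^2))$. With $M=m+1$,
$$G_{1m}=\frac1{2p_mM}\Big((M+1)P_{M/2-1}+2P_{M/2}-(M-1)P_{M/2+1}\Big),$$
where $P_0$ stands for the Dirac mass. The terms in $u^{-2}$ cancel at infinity. Apart from this Dirac mass, $G_{1m}$ is a rational function, and for $l\le2$
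\begin{equation}\label{eq:G1}
|G_{1m}^{(l)}(u)|\ll m^2(m+|u|)^{-4-l}.
\end{equation}
This holds for real $u$. When $m+|u|$ is large, it holds also for complex $u$ with $|\Im u|\le(m+|u|)/10$. Moreover, away from the origin,
\begin{equation}\label{eq:Gshift}
G_{nm}(u)=\sum_{j=1}^n\frac{2j(N-j)}N\,G_{1m}\big(u+i(N/2-j)\big).
\end{equation}
To see this, apply the linear rule $e^{-2a\varsigma}\mapsto P_a$ for $a$ of either sign. It turns multiplication by $\cosh(2a\varsigma)$ into the average of the shifts by $\pm ia$, which proves \eqref{eq:Gshift} for $m\ge n$. It also kills even functions of $\varsigma$, and $b_ne_m-b_me_n$ is even by the recurrence. This gives the case $m<n$.

\begin{proposition}\label{prop:affine}
If $z=(n,u)$ and $C|z|\le\Lambda$, then $\Nc\big(\alpha_z-c_n(k+u\omega)\big)\prec|z|^4/\Lambda^2$.
\end{proposition}
\begin{proof}
Put $R=|z|$. Let $\chi$ be a cutoff, smooth at scale $\Lambda$, equal to $1$ on $|z'|\le\Lambda$ and to $0$ on $|z'|\ge2\Lambda$. Here $z'=(m,u')$. Then
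$$v_n(u)-c_n\big(v_1(0)+uv_1'(0)\big)=\sum_m\int W(z')\,\Lc(\chi v)(z')\,du',$$
$$W(z')=G_{nm}(u-u')-c_n\big(G_{1m}(-u')+uG_{1m}'(-u')\big).$$
The weights in \eqref{eq:Gshift} are symmetric and have sum $c_n$. So Taylor's formula and \eqref{eq:G1} give
\begin{equation}\label{eq:far}
|W(z')|\ll R^4m^2|z'|^{-6}\qquad\text{for }|z'|\ge100R .
\end{equation}

Split $\Lc(\chi v)=\chi\Lc v+[\Lc,\chi]v$. For the first part we use Proposition \ref{prop:linear}, so we must integrate $|W|\,\Theta$ over $|z'|\le2\Lambda$. By \eqref{eq:far}, the range $|z'|\ge100R$ contributes $R^4\sum_m\int|z'|^{-2}du'\prec R^4$. In the range $|z'|\le100R$ we bound the three terms of $W$ separately. The first contributes
$$\ll\sum_m\frac{(n\wedge m)^2}{n\vee m}\,\frac{R^4}{m^2}\ll R^4 .$$
By \eqref{eq:G1}, the other two contribute $O(R^2\cdot R^2)$ and $O(R^3\cdot R)$. The Dirac mass in $G_{11}$ and its derivative are covered by Proposition \ref{prop:linear} at $(1,0)$. The first part therefore has norm $\prec R^4/\Lambda^2$.

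The second part is
$$[\Lc,\chi]v(z')=-p_m\sum_\pm\int s(u'-u'')\big(\chi(m\pm1,u'')-\chi(z')\big)\,v_{m\pm1}(u'')\,du''.$$
Together with its derivative, it is exponentially small in $\Lambda$ when $|z'|\le\Lambda/2$. Elsewhere, replace $v_{m\pm1}(u'')$ by $v_m(u')$ and use Lemma \ref{lem:local} for the difference. The first order terms in $\chi$ then cancel by symmetry, and $\|v_m\|_2\ll\Lambda$. So the $L^2$ norm is $\prec1/\Lambda$. By \eqref{eq:far}, $W$ has total variation $O(R^4/\Lambda^2)$ on $|z'|\ge\Lambda/2$. The second part thus obeys the same bound for $\Nc$.

Finally, $|v_n(u)+i\alpha_z|\ll|v_n(u)|^2\le n^2Q_n(u)$, and $|v_1'(0)+i\omega|=|v_1'(0)v_1(0)|\le Q_1(0)$. By Corollary \ref{cor:Q}, passing from $v$ to $\alpha_z$, $k$ and $\omega$ again costs $\prec R^4/\Lambda^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compare}}
Let $f=\alpha_z-c_n(k+u\omega)$. By \eqref{eq:bad}, the set $\{\rho<\half\}$ has measure $\prec\Lambda^2$. On its complement we use the decomposition given by Proposition \ref{prop:affine}. This yields
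$$\int\min(1,a^2f^2)\,d\nu\prec\Lambda^2+\frac{|a|\,|z|^4}{\Lambda^2}+\frac{a^2|z|^8}{\Lambda^6}.$$
Choose $\Lambda=C\ell$.\qed

\begin{rmk}\label{rmk:circuits}
Fix two types $z=(n,u)$ and $z'=(n',u')$ with $u\ne u'$. The plane that they span is an integrable brickwork circuit. Its height $B_{az+bz'}$ is close to $B(x,t)$, where $x=\lfloor ac_n+bc_{n'}\rfloor$ and $t=ac_nu+bc_{n'}u'$. For $|a|,|b|\ll\hbar^{-3}$, Theorem \ref{thm:compare} bounds the difference by $\hbar^{-3/4}\log^C(1/\hbar)$, which is $o(1/\hbar)$. So all these circuits have the limit $X^r$.
\end{rmk}

\section{Semi-classical limits: Proof of Main Theorem \ref{thm:main}}\label{sec:classical}

Let $R$ be a large integer and $z_\pm=(2R,\pm R)$. Assume that $|\eta R-\kappa|\ll1/R$. We compare the plane spanned by $z_\pm$ with the classical lattice of Section \ref{sec:def}. Since Theorem \ref{thm:compare} loses logarithms, the error must be polynomial in the size of the lattice.

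\subsection{One crossing}
Let $\Qc(f)=(2R+1)\int f(p)\,|p\rangle\langle p|\,dp$ be the quantization of the sphere by the usual coherent states of $V_{2R}$. We use the same letter for its tensor powers. This map is unital, completely positive and trace preserving. For smooth symbols it is multiplicative up to $O(1/R)$ in operator norm \cite{BMS}. The operator $E$ is the undeformed raising operator times a uniformly smooth function of $S/R$. Hence, for bounded complex $u$,
\begin{equation}\label{eq:symbol}
R^{-1}L_{2R}(Ru)=\Qc(\mathsf L(u))+O(1/R).
\end{equation}

Let $\Qc$ and $\Qc'$ be the quantizations on the two paths $z_+z_-$ and $z_-z_+$ around one square. The formula $\E f(p)f'(p')=\tau(\Qc(f)\Qc'(f'))$ defines a random pair $p,p'\in S^2\times S^2$ with uniform marginals.

\begin{lemma}\label{lem:crossing}
Equation \eqref{eq:refactor} defines a bi-Lipschitz, measure preserving bijection $\mathsf Y$. It is continuous in $\kappa$ and preserves $s_1+s_2$. Moreover $\E|p'-\mathsf Y(p)|^2\ll1/R$.
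\end{lemma}
\begin{proof}
Let $\mathsf T(w,p)$ and $\mathsf T'(w,p')$ be the two sides of \eqref{eq:refactor}. By \eqref{eq:symbol} and (F2), their quantizations agree up to $O(1/R)$. Expanding the square gives $\E|\mathsf T(w,p)-\mathsf T'(w,p')|^2\ll1/R$.

We have $\det\mathsf L(u)=\{iu\}^2-\{1\}^2$. At $iu=1$ the matrix $\mathsf L$ is Hermitian of rank one, and its image gives a diffeomorphism from the sphere to $\mathbb P^1$. When one factor of $\mathsf T'$ degenerates in this way, the other is invertible. So the image of $\mathsf T'$ at one value of $w$ determines $p_1'$, and its kernel at another determines $p_2'$. Both dependences are Lipschitz, uniformly in $\kappa$. The same is true for $\mathsf T$.

Let $R\to\infty$ with $\kappa$ fixed. Any limit of the coupling has uniform marginals and is carried by the closed set \eqref{eq:refactor}. This proves the existence of $\mathsf Y$ and the invariance of the measure. Continuity in $\kappa$ follows from uniqueness, and conservation of $s_1+s_2$ from $w\to i\infty$. The Lipschitz bound gives the last claim.
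\end{proof}

\subsection{Many crossings}
Consider a box of $\Z^2$ whose increasing paths have $N$ edges. The height of a vertex $o$, measured from the lower left corner, is a function $f$ of the $N$ points along any such path. Clearly $|f|\le N$.

\begin{lemma}\label{lem:degree}
The gradient of $f$ in one of the $N$ points has $L^1$ norm $O(N^2)$, for all values of the other points.
\end{lemma}
\begin{proof}
By continuity we may assume that $\kappa>0$. Let $o_-$ be the last vertex of the path with $o_-\le o$, and $o_+$ the first with $o_+\ge o$. The product of the matrices $\mathsf L$ along the path from $o_-$ to $o_+$ factors as $\mathsf T=\mathsf T_1\mathsf T_2$, along the straight segments $o_-\to o\to o_+$. It suffices to treat the sum $\Sigma$ of the variables $s$ on the first segment, which has some length $l$.

Put $\zeta=e^{-i\kappa w}$. Conjugate each $\mathsf L$ by $\mathrm{diag}(\zeta^{1/2},\zeta^{-1/2})$ and multiply it by $\zeta$. It becomes affine in $\zeta^2$. Its leading coefficient is upper triangular, with diagonal proportional to $(e^{\kappa s},e^{-\kappa s})$. Its constant coefficient is lower triangular, with this diagonal reversed. The polynomials $\det\mathsf T_1$ and $\det\mathsf T_2$ are coprime and do not depend on the points.

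It follows that the columns of $\mathsf T_1$ span the vector polynomials $\xi$ of degree at most $l$ such that $\adj(\mathsf T)\xi\equiv0$ modulo $\det\mathsf T_1$. There is exactly one solution with leading coefficient $(1,0)$. The first entry of its constant coefficient is a fixed multiple of $e^{-2\kappa\Sigma}$. By Cramer's rule, $e^{-2\kappa\Sigma}$ is rational of degree $O(N)$ in the coefficients of $\mathsf T$. These are linear in the variables $e^{\pm\kappa s},e,\bar e$ of any one point.

In these variables, meridians and parallels are arcs of curves of bounded degree. On each of them, by B\'ezout's theorem, $\Sigma$ is constant or takes every value $O(N)$ times. So its variation is $O(N^2)$. Integrate over meridians and parallels.
\end{proof}

For a real function $f$ of the points of a path and a self-adjoint $X$, put
$$d(f,X)^2=\big(\E f^2-\|\Qc f\|_2^2\big)+\|\Qc f-X\|_2^2 .$$
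This quantity has two useful properties. First, let $f,f'$ live on two paths, possibly of different types, and couple them through $\tau$ as above. Then
\begin{equation}\label{eq:coupling}
\big(\E|f-f'|^2\big)^{1/2}\ll d(f,X)+d(f',X).
\end{equation}
Second, Stinespring's dilation gives $\|\Qc(\phi f)-\Qc(\phi)\Qc(f)\|_2\le\|\phi\|_\infty\,d(f,X)$. Differentiating $\Qc(\phi e^{i\xi f})e^{-i\xi X}$ in $\xi$, we get
\begin{equation}\label{eq:multiplicative}
\|\Qc(\phi e^{i\xi f})-\Qc(\phi)e^{i\xi X}\|_2\le2|\xi|\,\|\phi\|_\infty\,d(f,X).
\end{equation}

\begin{proposition}\label{prop:egorov}
If the box contains $0$ and $(a,b)$, then on any of its increasing paths
$$d\big(\hf^\kappa(a,b),\,R^{-1}B_{az_++bz_-}\big)\ll N^4R^{-1/12}.$$
\end{proposition}
\begin{proof}
Let $f$ be as in Lemma \ref{lem:degree}, viewed as a function of one or two points. Let $p,p'$ be uniform, with $\E|p-p'|^2\ll1/R$. We use the inequality $|f(p)-f(p')|\ll|p-p'|\,(\mathcal M(p)+\mathcal M(p'))$, where $\mathcal M$ is the maximal function of $|\nabla f|$ \cite{H96}. Outside an event of probability $O(N^2R^{-1/6})$, we have $|p-p'|\le R^{-1/3}$ and both values of $\mathcal M$ are at most $R^{1/6}$. Thus
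\begin{equation}\label{eq:noise}
\E|f(p)-f(p')|^2\ll N^4R^{-1/6}.
\end{equation}

Quantization contracts $L^2$ norms. So on one square
$$\|\Qc'f-\Qc(f\circ\mathsf Y)\|_2^2\le\E|f(p')-f(\mathsf Yp)|^2,$$
and quantizing the remaining points can only decrease this error. By Lemma \ref{lem:crossing} and \eqref{eq:noise}, moving the path across a square changes the quantized height by $O(N^2R^{-1/12})$. After at most $N^2$ moves the path goes through $o$. There $f$ is a sum of variables $s$, and $\Qc(s)=S/(R+1)$. This bounds the second term of $d$.

The first term is the quadratic form of $1-\bigotimes_j\Qc_j^*\Qc_j$, which is at most $\sum_j(1-\Qc_j^*\Qc_j)$. Each $\Qc_j^*\Qc_j$ is a symmetric Markov kernel with mean square displacement $O(1/R)$, so \eqref{eq:noise} applies again. Now subtract the cases $o=(a,b)$ and $o=0$.
\end{proof}

\subsection{Convergence}
Let $\hbar^{1/200}\le\varepsilon\le\hbar^{1/400}$, $R=\lceil\varepsilon/\hbar\rceil$ and $\kappa=r\varepsilon$. Given $(x,t)$ in a bounded set, define real numbers $a_\pm=O(\varepsilon^{-3})$ by
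$$c_{2R}(a_++a_-)=x\hbar^{-2},\qquad c_{2R}\,R\,(a_+-a_-)=t\hbar^{-3}.$$
Apply Theorem \ref{thm:compare} to $(z_\pm,a_\pm)$. Here $\hbar\ell\ll\varepsilon^{1/4}$, so that $\eta\ell\to0$, as required. The numbers $a_\pm$ are within $O(1)$ of the integers $a,b$ in the definition of $\Xc^{r,\varepsilon}(x,t)$, and $\|\alpha_{z_\pm}\|_2\ll R$. With Lemma \ref{lem:trotter}, we get
$$\big\|X^{r,\hbar}(x,t)-2\hbar B_{az_++bz_-}\big\|_2\ll\varepsilon^{1/4}\log^C(1/\hbar).$$
Proposition \ref{prop:egorov}, with $N\ll\varepsilon^{-3}$ and $R\ge\varepsilon^{-199}$, now gives the basic estimate
\begin{equation}\label{eq:basic}
d\big(\Xc^{r,\varepsilon}(x,t),\,X^{r,\hbar}(x,t)\big)\ll\varepsilon^{1/5}.
\end{equation}
We use a single path for finitely many points $(x,t)$, and we choose it through the origin.

Given $\varepsilon^2\le\varepsilon'\le\varepsilon$, take $\hbar=\varepsilon^{400}$. Both classical fields are then close to the same quantum field. By \eqref{eq:coupling}, their finite dimensional laws are at quadratic Wasserstein distance $O(\varepsilon^{1/5})$. So these laws converge at that rate, and their limits define $X^r$. This proves (2).

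For (1), take $\varepsilon=\hbar^{1/200}$. The statement on covariances follows from \eqref{eq:basic}. The statement on exponentials follows by using \eqref{eq:multiplicative} once for each factor.

For (3), let $M=\sum_{x\le0}\sigma^3_x$ in a finite chain. The characteristic function of the measurement is $\tau(W_\xi)$, where $W_\xi=e^{i\xi\hbar M(t/\hbar^3)}e^{-i\xi\hbar M}$. In the infinite volume limit,
$$\partial_\xi W_\xi=iW_\xi\,\gamma_{\xi\hbar}\big(X^{r,\hbar}(0,t)\big),$$
where $\gamma_\beta$ is conjugation by $e^{i\beta M}$. This automorphism extends to $\Ac_-\otimes\Ac_+$ as the rotation of the past about the third axis, and $\Qc$ is covariant under it. By Lemma \ref{lem:degree}, a rotation of the past points by $O(\hbar)$ changes the classical height by $O(N^2\hbar^{1/2})$ in $L^2$. Hence, by \eqref{eq:basic}, $\gamma_{\xi\hbar}$ changes $X^{r,\hbar}(0,t)$ by $o(1)$. So $\|W_\xi-e^{i\xi X^{r,\hbar}(0,t)}\|_2\to0$, and (3) follows from (1).

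In (4), stationarity of the increments and the sign symmetry come from the invariance of $\tau$ under translations, time evolution and spin flip. At $t=0$ the heights form a simple random walk. Replacing $\hbar$ by $\lambda\hbar$ at fixed $\eta$ gives the scaling relation. Continuity in $r$ holds for $\Xc^{r,\varepsilon}$, and it passes to the locally uniform limit. It remains to see that $c_\star>0$.

\subsection{The limit moves}
Take $\eta=0$ and suppose that $c_\star=0$. The rate in (1) then gives $\|B(0,t)\|_2^2\ll t^{(2-\delta_0)/3}$ for $t\ge1$. Averaging Lemma \ref{lem:trotter} over $0\le t\le n^3$,
\begin{equation}\label{eq:absurd}
I_n:=\int\min(1,n^6\omega^2)\,d\nu\ll n^{2-\delta_0}.
\end{equation}
We contradict this with one exact covariance. Let $z=(n,n)$ and $\Lambda=n$. On $V_n$, the spin operators satisfy $\sum_aS^aS\,S^a=(\frac{n(n+2)}4-1)S$. Hence
$$\Phi_wS=\big(1-\pi(w)\big)S,\qquad\pi(w)=\frac1{(n-w)^2+(n+1)^2/4}.$$
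Put $\varpi=\prod_j(1-\pi(2^j))$, over the probes of $g$, so that $1-\varpi\prec n^{-2}$. By conservation of $S$ and Step 1 of Proposition \ref{prop:gap}, for $x\ge0$,
$$\tau\big(B_z\,U_g^xB_{(1,w)}\big)=\frac{n(n+2)}{12}\,\pi(w)\,\varpi^x .$$
Differentiate at $w=0$, where $\pi'(0)\asymp n^{-3}$. Then sum against the coefficients of $\mathsf m^2$ as a power series in $y_g$. Since $|\mathsf m^2|=\rho$,
\begin{equation}\label{eq:lower}
\frac1n\prec\int|\omega|\,|y_z-1|\,\rho\,d\nu .
\end{equation}

Now let $\epsilon=\delta_0/5$ and $R=\lfloor n^{1-\epsilon}\rfloor$. Subtract the conclusions of Proposition \ref{prop:affine} for $z_\pm=(2R,\pm R)$, and recall that $\|\alpha_{z_\pm}\|_2\ll R$. We obtain $\omega=\omega_1+\omega_2$, with
$$\int|\omega_1|\,\rho\,d\nu\prec n^{-1-\epsilon},\qquad\|\omega_2\|_2\prec n^{-2+2\epsilon}.$$
Use this decomposition on the set $\{|\omega|>n^{-3}\}$, whose measure is at most $I_n$. On its complement, use the Cauchy--Schwarz inequality and $\|y_z-1\|_2\ll n$. By \eqref{eq:absurd}, the right side of \eqref{eq:lower} is
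$$\prec n^{-1-\epsilon}+n^{-2+2\epsilon}\sqrt{I_n}\ll n^{-1-\delta_0/10}.$$
This is absurd for large $n$. Therefore $c_\star>0$, and the Main Theorem is proved.\qed

\end{document}
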